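\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\bil}[2]{\langle #1, #2 \rangle}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
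\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Schur--Weyl duality for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The mapping class group of a surface of genus at least two acts on the
moduli space of representations of its fundamental group in a compact
connected Lie group $G$. We find all measurable tensor fields, and all
higher order analogues of them, that are invariant under this action.
This proves Goldman's conjecture that the invariant differential forms
are generated by the symplectic forms. It also settles Andersen's
conjecture that the invariant differential operators are scalars,
which holds exactly when the center of $G$ has dimension at most one.
For simple $G$, the centralizer of the action on a tensor power of the
tangent bundle is a quotient of a Brauer algebra.
\end{abstract}
\maketitle

\section{Introduction}\noindent
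Let $\Sigma$ be a closed oriented surface of genus $g \ge 2$, with
fundamental group $\pi$, and let $H = H^1(\Sigma,\R)$. The mapping
class group $\Mod(\Sigma)$ acts on the torus $H^1(\Sigma,\R/\Z)$
through $\Sp_{2g}(\Z)$. This group is Zariski-dense in $\Sp(H)$, so the
two have the same tensor invariants. It follows that the invariant
differential forms on the torus are polynomials in the intersection
form, and that the centralizer of $\Mod(\Sigma)$ on $H^{\otimes r}$ is
a quotient of the Brauer algebra \cite{Br}.

The torus parametrizes homomorphisms from $\pi$ to the circle. If the
circle is replaced by a compact connected Lie group $G$, then the torus
becomes the moduli space $\operatorname{Hom}(\pi,G)/G$, and the action
is no longer linear. Each invariant symmetric bilinear form $B$ on the
Lie algebra of $G$ still gives an invariant $2$-form $\omega_B$
\cite{Go84}. Goldman conjectured that the $\omega_B$ generate the
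algebra of all invariant measurable differential forms
\cite[Conj.~2.2]{Go06}. In the same place he recorded a conjecture of
Andersen, that a differential operator commuting with $\Mod(\Sigma)$
must be a scalar \cite[Conj.~2.3]{Go06}. Both statements are to be read
on one connected component $X$ of the moduli space at a time.

In this paper we settle both conjectures for all $g \ge 2$ and all
compact connected $G$. We allow $\Sigma$ to have boundary, with
arbitrary prescribed conjugacy classes on the boundary circles, and we
allow $\Mod(\Sigma)$ to be replaced by any subgroup containing a
nonzero power of each nonseparating Dehn twist. Goldman's conjecture is
Theorem \ref{thm:forms}. By Theorem \ref{thm:operators}, Andersen's
conjecture holds if and only if the center of $G$ has dimension at most
one. Both results are cases of Theorem \ref{thm:main}, which describes
the invariant measurable sections of every natural bundle of finite
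order. For simple $G$ that theorem also gives a Schur--Weyl duality for
the tangent bundle (Theorem \ref{thm:SWD}), and it shows that $X$ has
no invariant connection and no invariant differential star product.

In degree zero, Goldman's conjecture says that the action is ergodic.
This was proved by Goldman \cite{Go97} for groups built from $\SU(2)$
and the circle, and by Pickrell and Xia \cite{PX02,PX03} in general;
see also \cite{GX} and the survey \cite{CMS}. We use their theorem. We
know of no earlier proof of either conjecture in full for a nonabelian
group. The closest results concern complex surfaces. Cantat and Loray
\cite{CL} studied invariant foliations and affine structures on the
$\operatorname{SL}_2$-character varieties of the four-holed sphere, and
determined the Malgrange groupoid of the Painlev\'e VI equation. Cantat
and Dujardin \cite{CD} used the shearing of parabolic automorphisms of
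projective surfaces to prove that invariant measures are hyperbolic.

Our strategy comes from the work of Doty and Giaquinto \cite{DG} on the
twin group. They pass from elements of infinite order to one-parameter
subgroups of a Zariski-closure, show that iterated brackets fill out a
classical Lie algebra, and then read off the centralizers from
classical invariant theory. In our setting there is no single linear
group, because the derivative of a mapping class varies from point to
point. However, at almost every point each Dehn twist determines a
unipotent jet that fixes all invariant objects, and the strategy can be
applied to the group these jets generate. The key step is Theorem
\ref{thm:density}, which says that this group is as large as possible.
In Zimmer's language \cite{Zi}, it computes the algebraic hull of the
jet cocycles of every order.

Sections \ref{sec:prelim} and \ref{sec:decomp} collect what we need
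about the moduli space. Section \ref{sec:jets} introduces the jet
groups, and Section \ref{sec:twists} attaches a unipotent jet to each
Dehn twist. The density theorem is proved in Section
\ref{sec:density}, and the invariants are determined in Section
\ref{sec:SWD}.

\section{Preliminaries}\label{sec:prelim}\noindent
From now on $\Sigma$ is a compact connected oriented surface of genus
$g \ge 2$ with $n \ge 0$ boundary circles, and mapping classes fix the
boundary pointwise. The group $\pi$ has standard generators
$a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n$ with the relation
\[
[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n = 1,
\qquad [a,b] = aba^{-1}b^{-1}.
\]
A \emph{curve} is a simple closed curve up to isotopy. We use the same
letter for a curve and for a loop representing it. The following facts
are in \cite[Ch.~1 and 4]{FM}. Twists about nonseparating curves
generate $\Mod(\Sigma)$. Any two pairs of curves crossing exactly once
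are related by a mapping class. The graph whose vertices are the
nonseparating curves, joined when they cross exactly once, is connected.

Let $G$ be a compact connected Lie group, and fix an invariant inner
product on its Lie algebra $\fg$. For $A \in G$ write $\fg^A$ for the
fixed space of $\Ad A$. We call $A$ \emph{regular} if $\fg^A$ is a
Cartan subalgebra. Fix conjugacy classes $C_1,\dots,C_n$ in $G$. Let
$R$ be the set of homomorphisms $\rho\colon \pi \to G$ with
$\rho(c_j) \in C_j$ whose centralizer is the center of $G$, and let $X$
be a connected component of $R/G$. The representations that we have
discarded form a null set.

We recall the structure of $X$ from \cite{Go84,GHJW}. It is a real
analytic manifold. Its tangent space $V$ at $[\rho]$ consists of the
classes of cocycles
\[
u\colon \pi \to \fg, \qquad
u(\gamma\delta) = u(\gamma) + \Ad\rho(\gamma)\,u(\delta),
\]
that restrict to a coboundary on each $\langle c_j\rangle$. The cup
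product and an invariant symmetric form $B$ on $\fg$ define a
$\Mod(\Sigma)$-invariant $2$-form $\omega_B$, which is linear in $B$.
The inner product gives a symplectic form $\omega$ of finite total
volume. All statements about measure refer to this volume, and
measurable objects that agree almost everywhere are identified.

\begin{thm}[\cite{PX02,PX03}]\label{thm:PX}
The group $\Mod(\Sigma)$ acts ergodically on $X$.
\end{thm}

\section{The decomposition $X = X_0 \times \cdots \times X_m$}
\label{sec:decomp}\noindent
The group $G$ has a finite cover $Z \times G_1 \times \cdots \times
G_m$, where $Z$ is a torus and the $G_i$ are simple and simply
connected. If $n=0$, remove a disc from $\Sigma$ and put $C_1 = \{1\}$.
Then $\pi$ is free, so every representation lifts to the cover. Two
lifts differ by a homomorphism from $\pi$ to a finite central subgroup.
Hence, up to null sets, $X$ is the quotient of a moduli space for the
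cover by a finite group of such homomorphisms. Invariant objects on $X$
pull back to that space, so in all proofs we may assume that
\[
G = Z \times G_1 \times \cdots \times G_m .
\]
Then $X = X_0 \times X_1 \times \cdots \times X_m$, and correspondingly
$V = V_0 \oplus \cdots \oplus V_m$.

Let $H$ be the first real cohomology of the closed surface of genus
$g$ obtained by capping off $\partial\Sigma$, and let $\fz = \Lie Z$.
The factor $X_0$ is a torsor under a torus with Lie algebra
$V_0 = H \otimes \fz$. Mapping classes act on it by affine maps whose
linear parts lie in $\Sp(H)$.

For $i \ge 1$ the manifold $R/G$ attached to $G_i$ is connected
(\cite[Thm.~7.2]{AMM} and \cite[Thm.~5.9]{SL}), and it has positive
dimension. In particular, an analytic function on $R$ that is nonzero
at one point is nonzero almost everywhere. We apply this to conditions
on the rank of an analytic family of vectors. Note that for regular $A$
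the space $\fg^A$ is spanned by gradients of characters, which are
analytic on all of $G$.

For the next two lemmas let $G$ be simple and simply connected. Let $T$
be a maximal torus with Lie algebra $\ft$, and let $\dot w$ represent a
Coxeter element $w$ of the Weyl group, of order $h$. We use the
following standard facts (see \cite{Ko}). The endomorphism $t \mapsto
[t,\dot w]$ of $T$ is surjective, and its kernel is the center of $G$.
The element $\dot w$ is regular and $(\Ad \dot w)^h = 1$. Every
$w$-orbit of roots has $h$ elements.

\begin{lem}\label{lem:coxeter}
If $D$ is a dense subset of $T$, then
$\sum_{t \in D} \fg^{\dot w t} = \ft^\perp$.
\end{lem}

\begin{proof}
The elements of $\dot w T$ form one orbit under conjugation by $T$. By
continuity, the sum is therefore the $T$-module generated by
$\fg^{\dot w}$. It lies in $\ft^\perp$ because $w$ fixes no nonzero
vector of $\ft$. For a root vector $e_\alpha$ in the complexification,
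$\sum_{j=0}^{h-1} (\Ad \dot w)^j e_\alpha$ is fixed by $\dot w$ and has
component $e_\alpha$ in the root space of $\alpha$. So the complexified
module contains every root space.
\end{proof}

\begin{lem}\label{lem:point}
There is $\rho_0 \in R$ such that $\rho_0(b_1) = \rho_0(b_2) = \dot w$
and each of $\rho_0(a_1)$, $\rho_0(a_2)$ generates a dense subgroup of
$T$.
\end{lem}

\begin{proof}
Choose $\rho_0(c_j) \in C_j \cap T$, and send $a_i, b_i$ to $1$ for
$i \ge 3$. Choose $c \in T$ with $[c,\dot w] = \rho_0(c_1\cdots
c_n)^{-1}$. The defining relation holds if we put $\rho_0(a_1) = t$ and
$\rho_0(a_2) = ct^{-1}$, and for almost every $t \in T$ both elements
generate dense subgroups. The centralizer of $\rho_0$ is the fixed
group of $w$ in $T$, which is the center.
\end{proof}

We return to a general product $G$.

\begin{lem}\label{lem:submersion}
The map $R \to G \times G$ given by $\rho \mapsto
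(\rho(a_1),\rho(b_1))$ is a submersion almost everywhere. In
particular, it pulls null sets back to null sets.
\end{lem}

\begin{proof}
This is clear for a torus, so let $G$ be simple. The commutator map is
a submersion at any pair with finite centralizer \cite{Go84}, and in
particular at $(\rho_0(a_2),\rho_0(b_2))$. So any small change in
$\rho_0(a_1)$ and $\rho_0(b_1)$ can be compensated on the second
handle. Thus the map is a submersion at $\rho_0$, and hence almost
everywhere.
\end{proof}

It follows that for almost every $\rho$ the holonomy of every
nonseparating curve is regular and generates a dense subgroup of a
maximal torus.

\section{Jet groups}\label{sec:jets}\noindent
For a real symplectic vector space $W \ne 0$ and $k \ge 1$, let
$\Sp^k(W)$ be the group of $k$-jets at $0$ of symplectomorphisms fixing
$0$. It is a connected real algebraic group, an extension of $\Sp(W)$
by a unipotent group. Its Lie algebra is
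\[
S^2W^* \oplus S^3W^* \oplus \cdots \oplus S^{k+1}W^*,
\]
with the Poisson bracket truncated above degree $k+1$. The first
summand is $\fsp(W)$. Each $S^dW^*$ is an irreducible $\fsp(W)$-module,
and consequently
\begin{equation}\label{eq:cubic}
\{S^3W^*, S^dW^*\} = S^{d+1}W^* \qquad (d \ge 2).
\end{equation}

An \emph{adapted chart} of $X$ is a product of Darboux charts of
$X_1,\dots,X_m$ with an affine chart of $X_0$ whose linear part lies in
$\Sp(H)$. The $k$-jets of adapted charts form a principal bundle over
$X$ with group
\[
\bS^k = \Sp(H) \times \Sp^k(V_1) \times \cdots \times \Sp^k(V_m),
\]
where the first factor is omitted if $\fz = 0$. Mapping classes act on
this bundle. So does the finite group of Section \ref{sec:decomp}, and
therefore the construction makes sense for every $G$. If $G$ is simple,
adapted charts are just Darboux charts.

A finite-dimensional real algebraic representation $E$ of $\bS^k$
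determines an associated vector bundle $E(X)$, which we call a
\emph{natural bundle}. Tensor bundles and bundles of differential
operators of bounded order are examples. The fiber $E_x$ carries an
action of the group $\bS^k_x \cong \bS^k$ of $k$-jets at $x$ of local
diffeomorphisms that fix $x$ and preserve adapted charts. A vector of
$E$ fixed by $\bS^k$ gives a section of $E(X)$, and we call such
sections \emph{constant}. A subrepresentation $E' \subset E$ gives a
subbundle $E'(X)$. Constant sections and these subbundles are invariant
under $\Mod(\Sigma)$. Our aim is to show that nothing else is.

\section{Dehn twists}\label{sec:twists}\noindent
Fix a maximal torus $T$ of $G$ and an open alcove for each $G_i$. Let
$\gamma$ be a curve whose holonomy is regular almost everywhere, and
let $U_\gamma \subset X$ be the open set where it is regular. For
$x = [\rho] \in U_\gamma$, the element $\rho(\gamma)$ is conjugate to a
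unique $\mu_\gamma(x) \in T$ whose $G_i$-components are exponentials of
points of the chosen alcoves. The conjugation identifies the
centralizer of $\rho(\gamma)$ with $T$, and identifies
$\ft_\gamma := \fg^{\rho(\gamma)}$ with $\ft$.

We need the following results of Goldman \cite{Go86,Go97}. Cutting
along $\gamma$ and regluing by an element of the centralizer defines a
symplectic action of $T$ on $U_\gamma$. This action preserves
$\mu_\gamma$, and with suitable signs any local logarithm of
$\mu_\gamma$ is a moment map. The Dehn twist about $\gamma$ acts by
\begin{equation}\label{eq:twist}
\tau_\gamma(x) = \mu_\gamma(x) \cdot x .
\end{equation}
For $\xi \in \ft_\gamma$, the differential at $x$ of the
$\xi$-component of the moment map is the linear form
\[
\ell_\gamma(\xi) \in V^*, \qquad
\ell_\gamma(\xi)(u) = \bil{\xi}{u(\gamma)} .
\]
If $\gamma$ and $\delta$ cross exactly once, at the base point, then for
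$\xi,\xi' \in \ft_\gamma$ and $\eta \in \ft_\delta$ we have
\begin{equation}\label{eq:bracket}
\{\ell_\gamma(\xi),\ell_\gamma(\xi')\} = 0, \qquad
\{\ell_\gamma(\xi),\ell_\delta(\eta)\} = \pm\bil{\xi}{\eta},
\end{equation}
where the sign depends only on the orientations.

Now fix $x \in U_\gamma$. For $y$ near $x$ put
\[
\lambda_\gamma(y) = \log\big(\mu_\gamma(y)\mu_\gamma(x)^{-1}\big) \in \ft,
\qquad q_\gamma(y) = \tfrac12 |\lambda_\gamma(y)|^2 .
\]
The Hamiltonian flow of $q_\gamma$ is $\phi_\gamma^s(y) =
\exp(s\lambda_\gamma(y)) \cdot y$. It fixes $x$. It preserves adapted
charts, because on $X_0$ it is affine and its linear part is a
transvection of $H$. So it defines a one-parameter subgroup of
$\bS^k_x$. The quadratic part of $q_\gamma$ at $x$ is
\begin{equation}\label{eq:N}
N_\gamma = \tfrac12 \sum_j \ell_\gamma(\xi_j)^2,
\end{equation}
where the $\xi_j$ form an orthonormal basis of $\ft_\gamma$. By
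\eqref{eq:bracket}, $N_\gamma$ acts on $V$ with square zero, so this
one-parameter subgroup is unipotent. Finally, \eqref{eq:twist} gives an
equality of germs at $x$,
\begin{equation}\label{eq:factor}
\tau_\gamma^j = \mu_\gamma(x)^j \circ \phi_\gamma^j \qquad (j \in \Z),
\end{equation}
in which $\mu_\gamma(x)^j$ acts as a fixed element of $T$.

The next proof is a form of Furstenberg's recurrence argument for the
Borel density theorem \cite{Fu}.

\begin{lem}\label{lem:recurrence}
Let $L$ be a measurable line subbundle of a natural bundle $E(X)$.
Suppose that $L$ is invariant under $\tau_\gamma^p$ for some $p \ge 1$.
Then for almost every $x$, the group $\phi_\gamma^s$ fixes the line
$L_x$ pointwise.
\end{lem}

\begin{proof}
By Lusin's theorem, $U_\gamma$ is covered up to a null set by countably
many compact sets $K$ on which $L$ is continuous. Fix one of them. The
map $(x,t) \mapsto (\tau_\gamma^p x, \mu_\gamma(x)^p t)$ preserves a
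finite measure on $U_\gamma \times T$. Apply Poincar\'e recurrence to
the sets $K \times O$, where $O$ runs over a countable base of
neighborhoods of $1$. For almost every $x \in K$ we obtain a sequence
of multiples $j \to \infty$ of $p$ such that $\tau_\gamma^j x \in K$
and $\mu_\gamma(x)^j \to 1$.

Along this sequence $\tau_\gamma^j x \to x$ inside $K$. Hence
$\tau_\gamma^j L_x = L_{\tau_\gamma^j x}$ tends to $L_x$, and
\eqref{eq:factor} shows that $\phi_\gamma^j L_x \to L_x$. Write the
action of $\phi_\gamma^s$ on $E_x$ as $\exp(sM)$ with $M$ nilpotent.
Let $v$ span $L_x$, and let $d$ be maximal with $M^d v \ne 0$. Then
$\phi_\gamma^j L_x$ tends to the line spanned by $M^d v$. So $v$ is a
multiple of $M^d v$, and $Mv = 0$.
\end{proof}

For the rest of the paper, $\Gamma$ denotes a subgroup of
$\Mod(\Sigma)$ that contains a nonzero power of the twist about each
nonseparating curve. Any subgroup of finite index is an example. The
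proof of the next lemma follows \cite{GX}.

\begin{lem}\label{lem:ergodic}
The group $\Gamma$ acts ergodically on $X$.
\end{lem}

\begin{proof}
Let $f$ be a $\Gamma$-invariant measurable function. Let $\gamma$ be
nonseparating, with $\tau_\gamma^p \in \Gamma$ and $p \ne 0$. For
almost every $x$, the element $\mu_\gamma(x)^p$ generates a dense
subgroup of $T$. By \eqref{eq:twist}, $f$ is then essentially constant
on almost every $T$-orbit, so it is invariant under $\tau_\gamma$.
These twists generate $\Mod(\Sigma)$, and Theorem \ref{thm:PX} applies.
\end{proof}

\section{Density}\label{sec:density}\noindent
This section is devoted to the following theorem, on which all of our
results rest.

\begin{thm}\label{thm:density}
Let $k \ge 1$. For almost every $x \in X$, the jets of the functions
$q_\gamma$, for $\gamma$ nonseparating, generate the Lie algebra of
$\bS^k_x$. Hence the unipotent elements $\phi_\gamma^1$ generate a
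Zariski-dense subgroup of $\bS^k_x$.
\end{thm}

There are three steps. First we show that the linear forms
$\ell_\gamma(\xi)$ span $V^*$. Next we treat $k=1$. The difficulty
there is that a twist supplies only the single quadratic form
\eqref{eq:N}, whose rank is in general the rank of $G$; brackets with
neighboring twists let us separate it into squares. Finally we produce
a cubic Hamiltonian, after which \eqref{eq:cubic} gives all higher
orders.

The first half of the next proof is related to the infinitesimal
transitivity of \cite{PX02} for the one-holed torus.

\begin{lem}\label{lem:span}
Suppose that $G$ is simple. For almost every $x$, the subspaces
$\ell_\gamma(\ft_\gamma)$, for $\gamma$ nonseparating, span $V^*$.
\end{lem}

\begin{proof}
Let $\Sigma_1$ be the one-holed torus carrying $a = a_1$ and $b = b_1$,
and let $\Sigma_2$ be its complement. Place the base point on their
common boundary. Let $\mathcal{E}$ be the set of nonseparating simple
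based loops in $\Sigma_2$. It generates $\pi_1(\Sigma_2)$, since it
contains $a_i$ and $b_i$ for $i \ge 2$, and one of $a_2c_j^{\pm1}$ for
each $j$. Up to inversion, its members form one orbit under the mapping
class group of $\Sigma_2$.

For $e \in \mathcal{E}$, the loops $e$ and $b$ touch without crossing.
So $eb^{\varepsilon}$ is simple for a suitable sign $\varepsilon$.
Twisting about $a$ shows that $ba^j$ and $e(ba^j)^{\varepsilon}$ are
simple for all $j \in \Z$. These curves are nonseparating, since they
have algebraic intersection $\pm1$ with $a$.

We claim that for almost every $\rho$, and all $e \in \mathcal{E}$,
\begin{enumerate}
\item the sum $\sum_j \ft_{ba^j}$ has codimension at most $\dim T$ in
  $\fg$, and $\ft_a \cap \ft_b = 0$;
\item $\ft_e + \sum_j \ft_{e(ba^j)^{\varepsilon}} = \fg$.
\end{enumerate}
By symmetry it is enough to take $e = a_2^{\pm1}$. These are rank
conditions, so we need only check them at the point $\rho_0$ of Lemma
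\ref{lem:point}. There $\ft_a = \ft_e = \ft$. The holonomies of the
$ba^j$ are dense in $\dot w T$, and those of the
$e(ba^j)^{\varepsilon}$ are dense in $\dot w^{\varepsilon} T$. Since
$w^{-1}$ is also a Coxeter element, Lemma \ref{lem:coxeter} gives both
(a) and (b).

Now let $u$ be a cocycle with $u(\gamma) \perp \ft_\gamma$ for all
nonseparating $\gamma$. We must show that $u$ is a coboundary. All
coboundaries satisfy the hypothesis, so we may subtract them freely.
Since $\ft_a^\perp$ is the image of $1 - \Ad\rho(a)$, we may assume
that $u(a) = 0$. Then $u(ba^j) = u(b)$, so $u(b)$ is orthogonal to
$\sum_j \ft_{ba^j}$.

The coboundaries of elements of $\ft_a$ also vanish on $a$. Their
values on $b$ fill the space $(1 - \Ad\rho(b))\ft_a$, which has
dimension $\dim T$ by (a). Again by (a), this space is the whole
orthogonal complement of $\sum_j \ft_{ba^j}$. So we may assume that
$u(b) = 0$ as well.

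For $e \in \mathcal{E}$ we now have $u(e(ba^j)^{\varepsilon}) = u(e)$
for all $j$. Hence $u(e) = 0$ by (b). Since $a$, $b$ and $\mathcal{E}$
generate $\pi$, we conclude that $u = 0$.
\end{proof}

For regular $A, B \in G$, define two quadratic forms on $\fg^A$ by
\[
\nu_A(\xi) = |\xi|^2, \qquad \kappa_{A,B}(\xi) = |\pr_B \xi|^2,
\]
where $\pr_B$ is the orthogonal projection onto $\fg^B$. Using the
inner product, we regard them as elements of $S^2\fg^A$. Their
difference lies in $\bigoplus_{i \ge 1} S^2\fg_i^A$, where $\fg_i = \Lie
G_i$.

\begin{lem}\label{lem:forms}
For almost every $(A,B) \in G \times G$, the forms
$\nu_A - \kappa_{A,BA^j}$, for $j \in \Z$, span
$\bigoplus_{i \ge 1} S^2\fg_i^A$.
\end{lem}

\begin{proof}
It suffices to find one pair $(A,B)$ and finitely many exponents $j$
such that $A$ and the $BA^j$ are regular and the corresponding forms
span. Indeed, the regularity conditions define a connected open set of
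full measure, since singular elements have codimension three. On that
set, spanning is an analytic rank condition.

Let $A$ generate a dense subgroup of $T$. Choose $y = \sum_{\alpha>0}
y_\alpha \in \ft^\perp$ with a nonzero component $y_\alpha$ in every
real root plane, and put $B = \exp(\epsilon y)$. Let $t \in T$ be
regular. For small $\epsilon$, the centralizer of $Bt$ is the conjugate
of $T$ by $\exp(\epsilon z + O(\epsilon^2))$, where
$z = (1 - \Ad t)^{-1}y$. Therefore, for $\xi \in \ft$,
\begin{align*}
(\nu_A - \kappa_{A,Bt})(\xi)
&= \epsilon^2\,|[z,\xi]|^2 + O(\epsilon^3) \\
&= \epsilon^2 \sum_{\alpha>0}
\frac{|y_\alpha|^2}{|1-t^\alpha|^2}\,\alpha(\xi)^2 + O(\epsilon^3).
\end{align*}
The functions $|1-t^\alpha|^{-2}$ are linearly independent, because
only one of them is unbounded near a general point of the identity
component of $\ker\alpha$. The powers of $A$ are dense in $T$. So there
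are finitely many $j \ne 0$ for which the leading terms at $t = A^j$
span the same space as the squares $\alpha^2$.

These squares span all quadratic forms on each simple factor. To see
this, let $\alpha'$ and $\alpha''$ be distinct simple roots of that
factor. The sum of the simple roots along the path joining them in the
Dynkin diagram is a root. Its square is $2\alpha'\alpha''$ plus
products of pairs at smaller distance, so the assertion follows by
induction on the distance. Taking $\epsilon$ small completes the proof.
\end{proof}

The following is a version of a familiar fact about groups generated by
symplectic transvections; compare \cite[\S4.4]{De}.

\begin{lem}\label{lem:join}
Let $\fh$ be a Lie subalgebra of $S^2V^*$. Let $W, W'$ be subspaces of
$V^*$ such that $S^2W \subset \fh$, $S^2W' \subset \fh$ and
$\{W,W'\} \ne 0$. Then $S^2(W+W') \subset \fh$.
\end{lem}

\begin{proof}
For $f \in W$ and $f' \in W'$ we have
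$\{f^2,f'^2\} = 4\{f,f'\}\,ff'$. So $ff' \in \fh$ for a dense set of
pairs $(f,f')$, and therefore for all pairs.
\end{proof}

\begin{prop}\label{prop:linear}
Theorem \ref{thm:density} holds for $k=1$.
\end{prop}

\begin{proof}
Let $\fh$ be the Lie algebra generated by the $N_\gamma$. There are
only countably many curves. By Lemma \ref{lem:submersion} we may
therefore assume that the holonomies of every pair of curves crossing
once satisfy Lemma \ref{lem:forms}, and that their Cartan subalgebras
are not orthogonal in any $\fg_i$. We may also assume that Lemma
\ref{lem:span} holds in each simple factor.

Extend $\ell_\gamma$ to a map $S^2\ft_\gamma \to S^2V^*$. Let $\delta$
cross $\gamma$ once, and put $A = \rho(\gamma)$ and $B = \rho(\delta)$.
By \eqref{eq:bracket}, the derivation $\{N_\gamma,-\}$ sends
$\ell_\delta(\eta)$ to $\pm\ell_\gamma(\pr_A\eta)$ and kills
$\ell_\gamma(\ft_\gamma)$. If the $\eta_j$ form an orthonormal basis of
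$\ft_\delta$, it follows that
\[
\{N_\gamma,\{N_\gamma,N_\delta\}\}
= \sum_j \ell_\gamma(\pr_A \eta_j)^2 = \ell_\gamma(\kappa_{A,B}).
\]
Also $2N_\gamma = \ell_\gamma(\nu_A)$. Replacing $\delta$ by its images
under the powers of $\tau_\gamma$ replaces $B$ by the elements $BA^j$,
up to conjugation by powers of $A$. So Lemma \ref{lem:forms} gives
\[
S^2W_{\gamma,i} \subset \fh \quad (i \ge 1), \qquad
\text{where } W_{\gamma,i} = \ell_\gamma(\ft_\gamma \cap \fg_i).
\]

Fix $i \ge 1$. List the nonseparating curves so that each one after the
first crosses an earlier one exactly once. For such a crossing pair,
$\{W_{\gamma,i},W_{\delta,i}\} \ne 0$ by \eqref{eq:bracket}. Applying
Lemma \ref{lem:join} repeatedly, we find that $\fh$ contains the
symmetric square of $\sum_\gamma W_{\gamma,i}$. By Lemma
\ref{lem:span} this is $S^2V_i^* = \fsp(V_i)$.

It follows that $\fh$ also contains the $V_0$-component of each
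$N_\gamma$. If $\fz \ne 0$, this component is a nonzero multiple of
$[\gamma]^2 \in S^2H^* = \fsp(H)$, and these elements span $\fsp(H)$.
\end{proof}

\begin{lem}\label{lem:nonlinear}
Suppose that $G$ is simple, and put $a = a_1$, $b = b_1$. For almost
every $x$, there is no Darboux chart centered at $x$ in which both
$q_a$ and $q_b$ have zero cubic term.
\end{lem}

\begin{proof}
For regular $A, B \in G$ put
\[
\theta(A,B) = \sum_{i,j} \bil{\xi_i}{\eta_j}^2,
\]
where the $\xi_i$ and $\eta_j$ are orthonormal bases of $\fg^A$ and
$\fg^B$. This depends only on the two Cartan subalgebras, and it equals
$\dim T$ exactly when they coincide. So $\theta$ is a nonconstant
analytic function on each product of two regular conjugacy classes.

Let $Y$ be the set of $y \in X$ with $\mu_a(y) = \mu_a(x)$ and
$\mu_b(y) = \mu_b(x)$. By Lemma \ref{lem:submersion}, for almost every
$x$ the set $Y$ is a submanifold near $x$, and the restriction of
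$\theta(\rho(a),\rho(b))$ to $Y$ has nonzero differential at $x$.

Suppose that a chart as in the statement exists at such a point. Let
$J_a$ and $J_b$ be the Jacobian matrices, in this chart, of the
Hamiltonian vector fields of $q_a$ and $q_b$. Their entries are
constant to first order at $x$, so the function $\tr(J_aJ_b)$ has zero
differential at $x$.

On the other hand, write $\lambda_a^i$ for the components of
$\lambda_a$ in an orthonormal basis, and $v_a^i$ for their Hamiltonian
vector fields. The vector field of $q_a$ is $\sum_i \lambda_a^i v_a^i$.
The $\lambda_a^i$ vanish on $Y$, so along $Y$ we have
$J_a = \sum_i v_a^i \otimes d\lambda_a^i$. The same holds for $b$. By
\eqref{eq:bracket}, along $Y$ we obtain
\[
\tr(J_aJ_b) = -\sum_{i,j} \{\lambda_a^i,\lambda_b^j\}^2
= -\theta(\rho(a),\rho(b)).
\]
This contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
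Write $\Lie \bS^k_x = \fs \ltimes \fn$, where $\fs = \Lie \bS^1_x$ is
semisimple and $\fn$ consists of the terms of degree at least three.
Let $\fh$ be the subalgebra generated by the $q_\gamma$. It maps onto
$\fs$ by Proposition \ref{prop:linear}.

First let $k = 2$. Then $\fn = \bigoplus_{i \ge 1} S^3V_i^*$ is abelian,
and its summands are irreducible and pairwise nonisomorphic
$\fs$-modules. So $\fh \cap \fn$ is the sum of some of them. By the
Levi--Malcev theorem, after conjugating by an element of $\exp\fn$ we
have $\fh = \fs \ltimes (\fh \cap \fn)$. Such a conjugation is a change
of adapted chart. If some $S^3V_i^*$ were missing from $\fh \cap \fn$,
then in the new chart of $X_i$ the $X_i$-component of every $q_\gamma$
would have zero cubic term. Lemma \ref{lem:nonlinear} rules this out
for almost every $x$. Hence $\fh \supset \fn$.

Now let $k > 2$. By \eqref{eq:cubic}, $\fn/[\fn,\fn]$ is the sum of the
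$S^3V_i^*$. The case $k=2$ shows that $\fh \cap \fn$ maps onto this
quotient. Since $\fn$ is nilpotent, $\fh \cap \fn = \fn$.

The last assertion follows because $\bS^k_x$ is connected and the
Zariski-closure of the group generated by $\phi_\gamma^1$ contains all
the $\phi_\gamma^s$.
\end{proof}

\section{Schur--Weyl duality}\label{sec:SWD}\noindent
We can now determine the invariants. Recall that $g \ge 2$, that $G$ is
any compact connected Lie group, that the boundary classes are
arbitrary, and that $\Gamma$ contains a nonzero power of each
nonseparating twist.

\begin{thm}\label{thm:main}
Let $E(X)$ be a natural bundle.
\begin{enumerate}
\item Every $\Gamma$-invariant measurable subbundle of $E(X)$ has the
  form $E'(X)$ for a subrepresentation $E'$ of $E$.
\item Every $\Gamma$-invariant measurable section of $E(X)$ is
  constant.
\end{enumerate}
\end{thm}

\begin{proof}
(a) By Lemma \ref{lem:ergodic} the subbundle has constant rank. Passing
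to an exterior power, we may assume that it is a line bundle $L$. By
Lemma \ref{lem:recurrence}, for almost every $x$ the line $L_x$ is
fixed by all the $\phi_\gamma^s$. By Theorem \ref{thm:density} it is
fixed by $\bS^k_x$. So it corresponds to the same line of $E$ in every
adapted chart at $x$. This defines a $\Gamma$-invariant measurable map
from $X$ to the projective space of $E$, and Lemma \ref{lem:ergodic}
shows that the map is constant.

(b) For an invariant section $\sigma$, apply (a) to the line spanned by
$(\sigma,1)$ in the bundle associated with $E \oplus \R$.
\end{proof}

It remains to apply classical invariant theory. The first fundamental
theorem for $\Sp(W)$ says that its tensor invariants are spanned by
complete contractions with the symplectic form \cite[Ch.~5]{GW}. If
$\dim W = 2N$, it follows that the Brauer algebra $\B_r(-2N)$ maps onto
the centralizer of $\Sp(W)$ on $W^{\otimes r}$. This map is injective
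exactly when $r \le N$ (see \cite{Br} and \cite[Ch.~10 and 12]{GW}).
Theorem \ref{thm:main}(b) now gives the following.

\begin{thm}\label{thm:SWD}
Suppose that $G$ is simple, and put
\[
2N = \dim X = (2g-2)\dim G + \sum_j \dim C_j .
\]
The algebra of measurable bundle endomorphisms of $(TX)^{\otimes r}$
that commute with $\Gamma$ is the image of $\B_r(-2N)$, acting by
signed permutations of the factors and contractions with $\omega$. The
action of $\B_r(-2N)$ is faithful if and only if $r \le N$. \qed
\end{thm}

Next we prove Goldman's conjecture.

\begin{thm}\label{thm:forms}
For every compact connected $G$, the algebra of $\Gamma$-invariant
measurable differential forms on $X$ is generated by the symplectic
forms $\omega_B$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:main}(b), the algebra is
\[
(\Lambda V^*)^{\bS^1} = \Lambda(H^* \otimes \fz^*)^{\Sp(H)}
\otimes \bigotimes_{i \ge 1} (\Lambda V_i^*)^{\Sp(V_i)} .
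\]
By the first fundamental theorem, each factor is generated in degree
two. The invariants of degree two in the first factor are the products
of the intersection form with elements of $S^2\fz^*$. In the $i$th
factor they are the multiples of the symplectic form of $X_i$. An
invariant symmetric form on $\fg$ is the sum of an element of
$S^2\fz^*$ and multiples of the Killing forms of the $\fg_i$. So the
invariants of degree two are exactly the $\omega_B$. Those with $B$
nondegenerate, which are symplectic, span this space.
\end{proof}

The torus with Lie algebra $H \otimes \fz$ acts on $X$ by
multiplication with central characters. So the symmetric algebra
$S(H \otimes \fz)$ acts on functions by differential operators.

\begin{thm}\label{thm:operators}
The algebra of differential operators on $X$, of finite order and with
measurable coefficients, that commute with $\Gamma$ is
$S(H \otimes \fz)^{\Sp(H)}$. It consists of scalars if and only if
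$\dim\fz \le 1$.
\end{thm}

\begin{proof}
The elements of $S(H \otimes \fz)^{\Sp(H)}$ commute with $\Gamma$,
since mapping classes act on $X_0$ by affine maps with linear part in
$\Sp(H)$. Conversely, let $D$ be an invariant operator of order at most
$d$. Its symbol of order $d$ is an invariant section of $S^d(TX)$, and
hence is constant. The group $\Sp(V_i)$ has no invariants of positive
degree in $S(V_i)$. So the symbol lies in
$S^d(H \otimes \fz)^{\Sp(H)}$. Subtract the corresponding operator and
use induction on $d$.

By the first fundamental theorem, $S(H \otimes \fz)^{\Sp(H)}$ is
generated by its part of degree two, which is isomorphic to
$\Lambda^2\fz$. This vanishes exactly when $\dim\fz \le 1$.
\end{proof}

\begin{rmk}
(i) Thus Andersen's conjecture holds for all semisimple groups and for
the unitary groups. It fails for a product of two circles, where the
intersection form defines an invariant operator of order two.

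(ii) We have not treated genus zero or one, and Theorem
\ref{thm:operators} does not extend to them as stated. For the closed
torus and a simple simply connected group, the moduli space is the
quotient of $T \times T$ by the Weyl group. If the rank is at least
two, the operator with constant symbol
$|\xi|^2|\eta|^2 - \bil{\xi}{\eta}^2$ is invariant and is not a scalar.
\end{rmk}

\begin{cor}
If $G$ is simple, then $X$ has no $\Gamma$-invariant measurable
Riemannian metric, almost complex structure, proper nonzero tangent
distribution, or affine connection.
\end{cor}

\begin{proof}
The group $\Sp(V)$ fixes no nonzero quadratic form, and it acts
absolutely irreducibly on $V$. This gives the first three statements.
The values of connections at a point form an affine space on which
$\Sp^2(V)$ acts, and the subgroup $\exp S^3V^*$ acts on it by
nontrivial translations. Embed this affine space as a hyperplane in a
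linear representation and apply Theorem \ref{thm:main}(b).
\end{proof}

A \emph{differential star product} is an associative product
$f \star f' = ff' + \sum_{j \ge 1} \hbar^j D_j(f,f')$, where the $D_j$
are bidifferential operators of finite order and the skew part of $D_1$
is a nonzero multiple of the Poisson bracket. Andersen \cite{An}
studied the construction of star products invariant under a symmetry
group, subject to a cohomological condition. For the mapping class
group we obtain an analogue of the Groenewold--van Hove theorem.

\begin{cor}
Suppose that $G$ is simple. Every $\Gamma$-invariant bidifferential
operator of finite order on $X$ is a linear combination of the product
and the Poisson bracket. In particular, $X$ has no $\Gamma$-invariant
differential star product.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}(b), an invariant operator $D$ is given in
Darboux charts by a fixed vector of the jet group. Invariance under
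$\Sp(V)$ gives $D = \sum_{d=0}^{l} \beta_d P^d$ with constants
$\beta_d$. Here $P^d(f,f')(0)$ is the contraction, by means of
$\omega$, of the Taylor terms of degree $d$ of $f$ and $f'$.

Suppose that $l \ge 2$ and $\beta_l \ne 0$. Let $(y,z)$ be a conjugate
pair of Darboux coordinates. The map $(y,z) \mapsto (y, z+y^l)$,
extended by the identity, is symplectic and fixes $0$. But
\[
D(z,z^l)(0) = 0, \qquad
D\big(z+y^l,(z+y^l)^l\big)(0) = \beta_l P^l(y^l,z^l)(0) \ne 0 .
\]
This contradiction proves the first statement.

An invariant star product would therefore have the form
$f \star f' = \beta ff' + \beta'\{f,f'\}$, for power series $\beta$ and
$\beta' \ne 0$ in $\hbar$. Its associator on $f_1,f_2,f_3$ would be
$\beta'^2\{\{f_1,f_3\},f_2\}$, which does not vanish identically.
\end{proof}

Finally, the result on sections passes to some much smaller groups.

\begin{cor}\label{cor:normal}
Suppose that $G$ is simple and simply connected. Let $\Delta$ be a
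normal subgroup of $\Mod(\Sigma)$ that acts ergodically on $X$ and
contains a nonzero power of the twist about $\gamma = [a_1,b_1]$. Then
every $\Delta$-invariant measurable section of a natural bundle is
constant.
\end{cor}

\begin{proof}
Choose a maximal family of $\Delta$-invariant sections of $E(X)$ that
are linearly independent almost everywhere. By ergodicity, every other
invariant section is a combination of these with constant coefficients.
Since $\Delta$ is normal, the subbundle they span is invariant under
$\Mod(\Sigma)$. By Theorem \ref{thm:main}(a) it is $E'(X)$ for a
subrepresentation $E'$.

By Lemma \ref{lem:submersion}, the map $\rho \mapsto \rho(\gamma)$ is a
submersion almost everywhere. So $\rho(\gamma)$ is regular and
$N_\gamma \ne 0$ almost everywhere. Lemma \ref{lem:recurrence} shows
that $q_\gamma$ acts as zero on $E'_x$. The kernel of the action of
$\Lie \bS^k$ on $E'$ is therefore an ideal that maps onto the simple
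algebra $\fsp(V)$. The quotient by this ideal is nilpotent. Since $\Lie
\bS^k$ is perfect, the quotient is zero, and $E'$ is a trivial
representation. Sections of $E'(X)$ are thus functions with values in
$E'$, and the invariant ones are constant by ergodicity.
\end{proof}

\begin{rmk}
For closed surfaces, the ergodicity hypothesis in Corollary
\ref{cor:normal} was verified by Funar and March\'e \cite{FuM} for the
Johnson kernel when $G = \SU(2)$, and by Bouilly \cite{Bo} for the
Torelli group. In those cases the conclusions of Theorems
\ref{thm:SWD}, \ref{thm:forms} and \ref{thm:operators} hold for these
subgroups as well.
\end{rmk}

\end{document}
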